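\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\tree}{\mathcal{T}}
\newcommand{\vn}{\mathsf{n}}
\newcommand{\vs}{\mathsf{s}}
\newcommand{\ve}{\mathsf{e}}
\newcommand{\vw}{\mathsf{w}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Lower bounds on volumes of fibered hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper, we estimate the volume of an arbitrary fibered hyperbolic
3-manifold from the combinatorics of its monodromy, with explicit constants
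that do not depend on the fiber. Let $V_3\approx 1.01494$ and
$V_{oct}\approx 3.66$ be the volumes of the regular ideal tetrahedron and
octahedron. Agol showed that a hyperbolic manifold containing an
incompressible surface has volume at least $2V_3|\chi(Guts)|$ \cite{A1}, and
Agol, Storm and Thurston raised the constant to $V_{oct}$ \cite{AST}. Lackenby
used guts to show that the volume of a hyperbolic alternating link is comparable
to its twist number \cite{La}. However, a fiber has no guts, and Kuessner showed that
in a punctured torus bundle no other surface does better \cite{Ku}.

For a pseudo-Anosov map $\phi$ of a surface $S$, Brock proved that the volume of
the mapping torus $M_\phi$ is comparable to the translation distance of $\phi$
in the pants graph, with constants depending on $S$ \cite{Br}. There are good
explicit upper bounds, such as that of Kojima and McShane \cite{KM}. The
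explicit lower bounds get weaker as $S$ grows. Futer and Schleimer \cite{FS}
bound the volume below by the translation distance in the arc graph times a
multiple of $\chi(S)^{-4}$. Aougab, Patel and Taylor \cite{APT} do the same for
the curve graph, with another negative power of $|\chi(S)|$. See also \cite{HT}
for pseudo-Anosov flows.

Much more is known when $S$ is a punctured torus. If $\phi$ is a cyclic word in
$L$ and $R$ with $T$ syllables, Gu\'eritaud proved that
$V_3T\leq \Vol(M_\phi)<V_{oct}T$ \cite{G1}. His lower bound uses the fact that
the monodromy triangulation is geometric. For other surfaces one has Agol's
veering triangulation \cite{A2}, and the role of $T$ is played by the number of
its \emph{toggle} (or \emph{hinge}) tetrahedra. Veering triangulations carry
angle structures \cite{HRST,FG}, but generically they are not geometric
\cite{FTW}. Moreover, they triangulate only the complement of the singular
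orbits, and filling these orbits back in lowers the volume.

We show that toggles nevertheless force volume. If the veering triangulation
has $N$ tetrahedra, of which $T$ are toggles, then
$$\tfrac14V_3\,T\ \leq\ \Vol(M_\phi)\ \leq\ 3\pi\,T\log(2+N/T).$$
This holds for every fiber, closed or punctured. It also holds for closed
hyperbolic manifolds carrying a pseudo-Anosov flow without perfect fits,
whether or not they fiber. The lower constant is within a factor of four of the
best possible. One consequence is that if $S$ is closed of genus $g$, and
$\|\phi\|_{\mathcal C}$ is the stable translation distance in the curve graph,
then
$$\Vol(M_\phi)\geq \tfrac18V_3\,(g-1)\,\|\phi\|_{\mathcal C}.$$
So the coefficient grows linearly with the genus, and this rate is optimal.

Section 2 contains the definitions and the main theorem, and Section 3 some
examples. The theorem is proved in Sections 4--6, and applied in Sections 7
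and 8.

\section{Definitions and statement of the main theorem}

All manifolds are orientable. Throughout, $M$ is a finite volume hyperbolic
3-manifold of one of two kinds. In each case $\Gamma=\pi_1M$ acts on a space
$P$, preserving an orientation and each of two transverse singular foliations,
which we call horizontal and vertical.
\begin{itemize}
\item $M=M_\phi$, where $\phi$ is a pseudo-Anosov map of a surface $S$ of
finite type. Then $P$ is the completion of the universal cover of $S$ in its
singular flat metric. The points added over the punctures count as singular
points, with infinitely many prongs.
\item $M$ is closed and carries a pseudo-Anosov flow without perfect fits. Then
$P$ is the orbit space of the flow.
\end{itemize}
Let $Z\subset P$ be the set of singular points, and let $M^\circ$ be $M$ minus
the singular orbits. A \emph{rectangle} is an embedded $I\times I$ in $P$ on
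which the foliations are the product foliations. Its interior misses $Z$. We
use two standard facts.
\begin{itemize}
\item[(F1)] The space $\tree$ of horizontal leaves is a tree, and vertical
segments project injectively to it. A leaf contains at most one singular point,
so we may regard $Z$ as a subset of $\tree$. For $p\in Z$, the components of
$\tree\setminus p$ correspond to the \emph{sectors} between consecutive
horizontal prongs at $p$, and there are at least three of them.
\item[(F2)] Suppose three disjoint vertical segments project onto the same arc
of $\tree$, whose endpoints are nonsingular leaves. If the outer two segments
miss $Z$, then so does the middle one.
\end{itemize}
For a mapping torus, $\tree$ is the dual $\RR$-tree. For a flow, it is
Hausdorff because nonseparated leaves produce perfect fits \cite{Fe}. In (F2)
the outer segments are sides of a quadrilateral of leaves, which is a rectangle
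by the Euler--Poincar\'e formula. We write $[x,y]$ for the arc from $x$ to $y$
in $\tree$.

A \emph{maximal rectangle} has a singular point in the interior of each side.
We call these points $\vn,\vw,\vs,\ve$, going counterclockwise from the top.
The labels are well defined up to a half turn. The Agol--Gu\'eritaud
construction \cite{A2,G2}, \cite[\S4]{LMT} says that $\Gamma$ acts freely on
the maximal rectangles, and that their orbits are the tetrahedra of a finite
ideal triangulation of $M^\circ$, the \emph{veering triangulation}. Its edges
come from pairs of singular points at opposite corners of a rectangle. The
orderings $(\vn,\vw,\ve,\vs)$ orient the tetrahedra coherently. The two faces
containing $\vw\ve$ are the bottom of the tetrahedron, and the two containing
$\vn\vs$ are the top. A tetrahedron is a \emph{toggle} if the slopes of
$\vw\ve$ and $\vn\vs$ have opposite signs.

\begin{theorem}\label{main}
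Let $M$ be as above. If the veering triangulation of $M^\circ$ has $N$
tetrahedra, of which $T$ are toggles, then
$$\tfrac14V_3\,T\ \leq\ \Vol(M)\ \leq\ \Vol(M^\circ)\ \leq\
3\pi\,T\log(2+N/T).$$
\end{theorem}

We will count toggles one prong at a time. Let $\ell$ be a horizontal prong at
$p\in Z$, drawn pointing to the right. A \emph{neighbor} of $\ell$ is a point
$q\in Z$ such that $p$ and $q$ are opposite corners of a rectangle with one side
in $\ell$. The neighbor is \emph{upper} or \emph{lower} according to the side of
$\ell$ on which it lies. List the neighbors as $q_i$, $i\in\ZZ$, so that their
rectangles get narrower as $i$ increases. On each side of $\ell$ the rectangles
then get taller. So the upper neighbors occur in order along a ray from $p$ in
$\tree$, and so do the lower neighbors. Both kinds occur, and the sequence is
periodic under the infinite cyclic stabilizer of $\ell$. Recording the side of
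each $q_i$ gives a cyclic word in two letters, the \emph{word} of $\ell$. A
\emph{syllable} is a maximal run of one letter.

Extend the rectangle spanned by $p$ and $q_i$ upward and downward as far as
possible. This gives a maximal rectangle $R_i$ with $\vw=p$ and $\ve=q_i$. Its
vertices $\vn$ and $\vs$ are the first upper and the first lower neighbor after
$q_i$, and $q_{i+1}$ is whichever of the two lies farther to the right. So $R_i$
is a toggle exactly when $q_i$ and $q_{i+1}$ lie on opposite sides of $\ell$.
Every maximal rectangle arises in this way twice, once from $\vw$ and once from
$\ve$. Therefore
\begin{equation}\label{syll}
\text{the words of all $\Gamma$-orbits of prongs have $2T$ syllables in total.}
\end{equation}

Let $k_i$ be the first neighbor after $q_i$ on the other side of $\ell$. Then
$f_i=(p,q_i,k_i)$ is a bottom face of $R_i$, and $f_{i+1}=(p,\vn,\vs)$ is a top
face. Every face has this form for exactly one $\ell$ and $i$, with $p$ its
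vertex of middle height. We call the edge $pk_i$ the \emph{pivot} of $f_i$. It
is constant along each syllable, and it is always an edge of $f_{i+1}$. Seen
from $q_i$, the points $p$ and $k_i$ are successive neighbors on one side of a
prong. Conversely, two successive neighbors on one side of a prong at $q$ span a
face with $q$, whose pivot joins them.

For the drilled manifold we expect Gu\'eritaud's constant.

\begin{conjecture}\label{conj}
$\Vol(M^\circ)\geq V_3T$.
\end{conjecture}

\section{Examples}

\begin{example}
For a punctured torus bundle, $N$ is the length of the $LR$ word and $T$ is its
number of syllables. The figure-eight knot complement has $T=2$ and volume
$2V_3$, so the lower constant in Theorem \ref{main} cannot exceed $V_3$. The
words $L^nR$ give bounded volume, so $T$ cannot be replaced by $N$.
\end{example}

\begin{example}
Let $S\to T^2$ be a branched cover of degree $d$, ramified at every preimage of
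the origin and nowhere else. Let $\phi$ be a lift of a linear Anosov map whose
word has $k$ syllables. Each maximal rectangle of the punctured torus has $d$
lifts, so $T=dk$. Thus the closed manifold $M_\phi$ has volume at least
$\frac14V_3dk$. By \cite{G1} its volume is less than $V_{oct}dk$.
\end{example}

\begin{example}\label{sharp}
On a closed surface of genus $g$, take filling curves $a,b$ that meet $O(g)$
times, and let $\phi=T_a^nT_b^{-n}$. For large $n$, the number
$\|\phi\|_{\mathcal C}$ is bounded below independently of $g$ \cite{AT}. The
manifold $M_\phi$ is a Dehn filling of $S\times S^1$ with $a$ and $b$ drilled out
of two fibers. The drilled manifold can be triangulated with $O(g)$ tetrahedra,
so $\Vol(M_\phi)=O(g)$. Hence the linear growth in Theorem \ref{graphs} cannot
be improved.
\end{example}

\section{Gromov norm and cocycles}

As in \cite{A1}, the lower bound comes from the Gromov norm. We use it in dual
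form. An alternating function $c:Z^4\to\RR$ is a \emph{cocycle} if
$\sum_{j=0}^4(-1)^jc(x_0,\dots,\widehat{x_j},\dots,x_4)=0$ for all
$x_0,\dots,x_4\in Z$.

\begin{lemma}\label{gromov}
If $c$ is a $\Gamma$-invariant cocycle with $|c|\leq C$, then
$$\sum_R c(\vn,\vw,\ve,\vs)\leq C\,\Vol(M)/V_3,$$
where $R$ runs over the orbits of maximal rectangles.
\end{lemma}

\begin{proof}
Truncate the cusps of $M$, if there are any. In the universal cover, crush to a
point each boundary component, and a tube about each singular orbit. The result
is the complex $X$ with one tetrahedron for each maximal rectangle, and with
vertex set $Z$. Since $\Gamma$ acts freely on $X\setminus Z$, there is an
equivariant function $r:X\to Z$ which is the identity on $Z$. It need not be
continuous.

To a singular 3-simplex in $X$, assign the value of $c$ on the $r$-images of its
vertices. This is an invariant singular cocycle of $(X,Z)$, bounded by $C$. It
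pulls back to a cocycle of $(M,\partial M)$ with the same bound. The crushing map
has degree one over every tetrahedron. So in the homology of
$C_*(X,Z;\RR)_\Gamma$, it takes $[M,\partial M]$ to the sum of the oriented
tetrahedra. The sum in the lemma is therefore the value of our cocycle on
$[M,\partial M]$, which is at most $C\|[M,\partial M]\|$. By the theorem of Gromov
and Thurston, $\|[M,\partial M]\|=\Vol(M)/V_3$ \cite[Chapter 6]{Th}.
\end{proof}

\section{Lower bound on volume}

Agol's proof depends on the fact that a piece of a cycle contributes to at most
one component of the guts in the universal cover. Here prongs take the place of
the guts, and a simplex will contribute to at most four of them. The first
inequality of Theorem \ref{main} follows from Lemma \ref{gromov} and the next
lemma.

\begin{lemma}\label{cocycle}
There is a $\Gamma$-invariant cocycle $c$ with $|c|\leq4$ and
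$\sum_R c(\vn,\vw,\ve,\vs)=T$.
\end{lemma}

\begin{proof}
There are five steps:\newline
Step 1: Define a cocycle $c_\ell$ for each horizontal prong $\ell$.\newline
Step 2: Show that a nonzero value of $c_\ell$ produces a rectangle.\newline
Step 3: Show that at most four $c_\ell$ are nonzero on any quadruple.\newline
Step 4: Find the prongs that contribute on a veering tetrahedron.\newline
Step 5: Add up the contributions.

\medskip
Step 1: Let $\ell$ be a prong at $p$, with neighbors $q_i$. Let $Z^-$ be the set
of singular points in the sector immediately below $\ell$, and let
$Z^+=Z\setminus Z^-$. In particular $p\in Z^+$. For $x\in Z$, put
$$d(x)=\sup\{i: q_i\in[p,x]\}\in\ZZ\cup\{\pm\infty\}.$$
Then $d(p)=-\infty$ and $d(q_i)=i$. Let $\epsilon(x,y)$ be $1$ if $d(x)>d(y)$,
and $0$ otherwise. For $x,x'\in Z^+$ and $y,y'\in Z^-$, define
$$c_\ell(x,x',y,y')=\epsilon(x,y)-\epsilon(x',y)-\epsilon(x,y')+\epsilon(x',y').$$
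This is antisymmetric in $x,x'$ and in $y,y'$. So it extends to an alternating
function on $Z^4$ which vanishes unless exactly two arguments lie in $Z^-$. It
does not change if we shift the indices of the neighbors, so
$c_{\gamma\ell}\circ\gamma=c_\ell$ for $\gamma\in\Gamma$.

For fixed $y,y'$, the formula has the form $h(x)-h(x')$. This gives the cocycle
identity for five points of which three lie in $Z^+$. The case of three in
$Z^-$ is the same, and in all other cases every term vanishes. If
$d(x)\geq d(x')$, then $\epsilon(x,\cdot)-\epsilon(x',\cdot)$ takes only the
values $0$ and $1$. So $|c_\ell|\leq1$.

\medskip
Step 2: Suppose that $c_\ell(x,x',y,y')\neq0$, with $x,x'\in Z^+$ and
$y,y'\in Z^-$. The arc $[y,y']$ lies in the component of $\tree\setminus p$ below
$\ell$, and $[x,x']$ lies in the complement of that component. So these arcs are
disjoint. Let $\beta$ be the \emph{bridge} between them, that is, the shortest
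arc meeting both. It is nondegenerate and contains $p$. Four points of a tree can
be paired off into disjoint arcs in at most one way. So the pairing and the
bridge depend only on the four points, and not on $\ell$.

Since $c_\ell\neq0$, we have $d(x)\neq d(x')$. So some neighbor $q$ lies in
exactly one of $[p,x]$ and $[p,x']$. It is an upper neighbor, and it lies in
$[x,x']$. Likewise some lower neighbor $q'$ lies in exactly one of $[p,y]$ and
$[p,y']$, and hence in $[y,y']$. Therefore $\beta\subset[q,q']$.

The rectangles spanned by $p,q$ and by $p,q'$ meet along an initial segment of
$\ell$. So their union contains a thin rectangle $Q_\ell$ which projects onto
$[q,q']$, has $p$ in the interior of a vertical side, and contains an initial
segment of $\ell$. Call that side $v_\ell$.

\medskip
Step 3: Fix four points, and consider the prongs $\ell$ with $c_\ell\neq0$ on
them. By Step 2, each is based at a point of the same arc $\beta$.

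If $\ell$ is based at an endpoint of $\beta$, then the sector immediately below
$\ell$ is the one containing the rest of $\beta$. This determines $\ell$. So
there are at most two such prongs.

Suppose three of the prongs are based in the interior of $\beta$. Choose a subarc
$\beta'\subset\beta$ with nonsingular endpoints, having their base points in its
interior. Orient the horizontal leaf $\lambda$ at one end of $\beta'$. Each
$Q_\ell$ meets $\lambda$ in an interval, which either begins or ends on
$v_\ell$. Reversing $\lambda$ if necessary, we find two prongs $\ell_1,\ell_2$
for which it begins there. If $v_{\ell_1}$ and $v_{\ell_2}$ meet $\lambda$ at the
same point, then the two rectangles agree near this side over $\beta'$, and so
$\ell_1=\ell_2$. Otherwise, say that $v_{\ell_1}$ comes first. Over $\beta'$,
take a vertical segment inside $Q_{\ell_1}$ close to $v_{\ell_1}$, and another
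inside $Q_{\ell_2}$. They miss $Z$, and $v_{\ell_2}$ lies between them. This
contradicts (F2).

So at most four $c_\ell$ are nonzero on any quadruple. Hence $c=\sum_\ell c_\ell$,
summed over all horizontal prongs in $P$, is an invariant cocycle with
$|c|\leq4$.

\medskip
Step 4: Let $R$ be a maximal rectangle, and suppose that $c_\ell$ is nonzero on
its vertices. We claim that $\ell$ is the prong entering $R$ from $\vw$ or from
$\ve$.

In $\tree$, the points $\vw$ and $\ve$ lie in the interior of $[\vn,\vs]$. So
$\beta=[\vw,\ve]$, and each $a\in\{\vw,\ve\}$ is paired with the point
$a^*\in\{\vn,\vs\}$ next to it along this arc. Let $p\in\beta$ be the base point
of $\ell$.

Suppose that $p$ is in the interior of $\beta$, and let $\lambda$ be a
nonsingular leaf in $\beta$. Since $p\notin R$, the side $v_\ell$ crosses
$\lambda$ outside $R$. Say it crosses beyond the vertical side of $R$ that
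contains $a$. By Step 2, one end of the projection of $Q_\ell$ lies in
$[p,a^*]\setminus[p,a]$. So the projections of $Q_\ell$ and $R$ both contain an
arc from $\lambda$ to a nonsingular leaf past $a$. Over this arc, take a vertical
segment inside $Q_\ell$ close to $v_\ell$, and another inside $R$. The side of $R$
through $a$ lies between them, contradicting (F2).

So $p\in\{\vw,\ve\}$. The sector below $\ell$ contains the other pair of
vertices. Since $d(p^*)\neq d(p)$, the sector above $\ell$ contains $p^*$. These
two sectors meet along the prong entering $R$ from $p$. As there are at least
three sectors at $p$, they share no other prong. This proves the claim.

\medskip
Step 5: Let $\ell$ enter $R$ from $\vw$, so that $R=R_i$ and $\ve=q_i$. If $q_i$
is an upper neighbor, then three vertices lie in $Z^+$, and $c_\ell$ vanishes.
If $q_i$ is a lower neighbor, then $\vn,\vw\in Z^+$ and $\ve,\vs\in Z^-$. Since
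$d(\vw)=-\infty$ and $d(\vn)>d(\ve)$, we get
$$c_\ell(\vn,\vw,\ve,\vs)=1-\epsilon(\vn,\vs).$$
This is $1$ if $q_{i+1}=\vn$, and $0$ if $q_{i+1}=\vs$. A half turn permutes the
four labels evenly, so the same computation applies to the prong entering from
$\ve$. Thus $\sum_R c(\vn,\vw,\ve,\vs)$ counts the places in the words where a
lower neighbor is followed by an upper one. In a cyclic word, half of the
syllables end in this way. By \eqref{syll}, the sum is $T$.
\end{proof}

\section{Upper bound on volume}

The manifold $M^\circ$ is hyperbolic \cite{HRST}, and Dehn filling does not
increase volume \cite{Th}. So it remains to prove the last inequality of Theorem
\ref{main}. We estimate the $L^2$-torsion, a method that Liu has also used to
bound volume \cite{Li}.

Write $\det$ for the Fuglede--Kadison determinant over $G=\pi_1M^\circ$. It is
unchanged by elementary row operations and multiplicative on injective block
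triangular matrices, and $\det(1-\gamma)=1$ if $\gamma$ has infinite order
\cite[\S3.2]{Lu}. L\"uck and Schick proved that $M^\circ$ is $L^2$-acyclic, with
$L^2$-torsion $-\Vol(M^\circ)/6\pi$ \cite{LS}. Let $C_3\to C_2\to C_1$ be the
complex of free $\ZZ G$-modules generated by the tetrahedra, faces and edges in
the universal cover. It is the dual of the chain complex of a spine. Split the
faces into two invariant sets of $N$ orbits each, so that $C_2=C_2'\oplus C_2''$.
If the component $\partial'':C_3\to C_2''$ is injective on $\ell^2$ with nonzero
determinant, then by \cite[Lemma 3.1]{DFL} so is $\partial':C_2'\to C_1$, and
\begin{equation}\label{torsion}
\Vol(M^\circ)/6\pi=\log\det\partial'-\log\det\partial''.
\end{equation}

\begin{lemma}
$\Vol(M^\circ)\leq3\pi T\log(2+N/T)$.
\end{lemma}

\begin{proof}
Replace $P$ by the universal cover of $P\setminus Z$, with the singular points
put back. Both sides of the inequality are multiplicative in finite covers of
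$M^\circ$. So we may assume that $G$ preserves an orientation of the horizontal
foliation. Each prong now points right or left. Let $C_2'$ be spanned by the
faces $f_i$ of rightward prongs, and $C_2''$ by those of leftward prongs.

Each tetrahedron is $R_i$ for exactly one leftward prong, and
$\partial''R_i=f_{i+1}-f_i$. So $\partial''$ has one cyclic block for each orbit
of leftward prongs. The block has determinant $\det(1-\gamma)=1$, where $\gamma$
generates the stabilizer of the prong.

Orient every edge to the right. An edge $e$ is $pq_i$ for exactly one rightward
prong and index $i$. With a suitable orientation, $f_i$ has boundary
$$e-\sigma(e)-\rho(e),\qquad\text{where }\sigma(e)=k_iq_i,\quad\rho(e)=pk_i.$$
Thus $\partial'=1-\sigma-\rho$. The map $\sigma$ fixes the right endpoint of $e$
and moves the left endpoint to the next neighbor on the same side. So it is a
bijection on edges, with infinite orbits. Call an edge \emph{special} if it is in
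the image of $\rho$. Rightward prongs have $T$ syllables in total, so the number
$n$ of $G$-orbits of special edges is at most $T$.

Consider the cycles of $\sigma$ on $G$-orbits of edges. The edges of a cycle with
no special edge occur in no other rows, and they give a diagonal block of
determinant $1$. Discard these cycles. For a special edge $e$, let $m\geq1$ be
least such that $\sigma^me$ is special. Add the rows of
$\sigma e,\dots,\sigma^{m-1}e$ to the row of $e$. It becomes
$$e-\sigma^me-\sum_{j=0}^{m-1}\rho(\sigma^je),$$
which involves only special edges. These rows form an $n\times n$ matrix $B$.
The diagonal block of the remaining edges is unitriangular, so
$\det\partial'=\det B$.

The $m+2$ edges in the displayed row are distinct. Indeed, two of them join one
point to distinct neighbors, and the others join successive pairs of neighbors
of that point. The numbers $m$ add up to at most $N$. So the von Neumann trace
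satisfies $\tr(BB^*)\leq N+2n$. Jensen's inequality for the spectral measure of
$BB^*$ gives
$$2\log\det B\leq n\log(2+N/n)\leq T\log(2+N/T),$$
since the middle term increases with $n$. Now apply \eqref{torsion}.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Arc graphs and curve graphs}

Let $M=M_\phi$, and let $S^\circ$ be $S$ minus its singular points. Write
$\|\phi\|_{\mathcal A}=\lim d(a,\phi^na)/n$ for the stable translation distance
in the arc graph of $S^\circ$, where disjoint arcs are adjacent. If $S$ is closed,
define $\|\phi\|_{\mathcal C}$ in the same way using the curve graph of $S$.
Minsky and Taylor developed the relation between veering triangulations and arc
graphs \cite{MT}. Here we only need a count of toggles.

\begin{theorem}\label{graphs}
For every pseudo-Anosov map $\phi$ of a surface $S$ of finite type,
$$\Vol(M_\phi)\geq\tfrac14V_3\,|\chi(S^\circ)|\,\|\phi\|_{\mathcal A}.$$
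If $S$ is closed, then also
$\Vol(M_\phi)\geq\frac1{16}V_3\,|\chi(S)|\,\|\phi\|_{\mathcal C}$.
\end{theorem}

The veering triangulation of a mapping torus is layered \cite{A2,G2}. Its lift
to $S^\circ\times\RR$ is given by a $\phi$-periodic sequence of ideal
triangulations of $S^\circ$, which we call \emph{layers}. Successive layers
differ by one flip, and the flips are the tetrahedra. So a period contains $T$
toggles.

\begin{lemma}\label{persist}
Let $\tau$ be a layer, and let $\tau'$ be the layer immediately after the $j$-th
toggle following $\tau$. Then at least $2|\chi(S^\circ)|-2(j-1)$ faces of $\tau$
have their pivots in $\tau'$.
\end{lemma}

\begin{proof}
A layer has $2|\chi(S^\circ)|$ faces. A flip changes two of them, replacing $f_i$
by $f_{i+1}$ for each of two prongs. So we can follow each face of $\tau$ through
the later layers. A flip which is not a toggle leaves its pivot unchanged. A
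toggle changes the pivot, but the old pivot is still an edge of the next layer.
So the pivot of a face lies in $\tau'$ unless the face takes part in one of the
first $j-1$ toggles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graphs}]
Given $j$, choose layers $\tau_0,\tau_1,\dots$ so that each comes immediately
after the $j$-th toggle following the one before. Then $\tau_r$ lies
$rj/T+O(1)$ periods after $\tau_0$.

First take $j=|\chi(S^\circ)|$. By Lemma \ref{persist}, $\tau_r$ and $\tau_{r+1}$
share an edge $e_r$. The edges $e_{r-1}$ and $e_r$ lie in one layer, so they are
equal or disjoint. Thus $d(e_0,e_r)\leq r$. There are finitely many layers modulo
$\phi$, so letting $r\to\infty$ gives
$|\chi(S^\circ)|\,\|\phi\|_{\mathcal A}\leq T$.

Now let $S$ be closed, with $s$ singular points, and take
$j=|\chi(S)|=|\chi(S^\circ)|-s$. Regard the layers as triangulations of $S$. Let
$K$ consist of the $s$ vertices and the edges common to $\tau_r$ and
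$\tau_{r+1}$. By Lemma \ref{persist}, at least $2s+2$ faces of $\tau_r$ have an
edge in $K$.

We claim that $K$ contains an essential simple closed curve. If not, add to $K$
all the disks bounded by its embedded cycles. The result is a subcomplex of
$\tau_r$ with contractible components. If it has $e$ edges and $f$ faces, then
$s-e+f\geq1$. The number of faces of $\tau_r$ having an edge in this subcomplex is
at most $f+(2e-3f)\leq2s-2$, a contradiction.

So we have an essential curve $\alpha_r\subset\tau_r\cap\tau_{r+1}$ for each $r$.
The curves $\alpha_{r-1}$ and $\alpha_r$ are embedded cycles in one
triangulation, so their intersection number is at most $s$. Every singularity has
at least three prongs, so $s\leq2|\chi(S)|$. Two curves that meet at most
$|\chi(S)|$ times cannot fill $S$, and so have distance at most $2$. If
$\alpha_{r-1}$ and $\alpha_r$ meet more often than this, apply the surgery in the
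proof of \cite[Lemma 2.1]{He}. It gives an essential curve meeting $\alpha_{r-1}$
at most once, and meeting $\alpha_r$ at most $s/2\leq|\chi(S)|$ times. In either
case $d(\alpha_{r-1},\alpha_r)\leq4$. As before, we get
$|\chi(S)|\,\|\phi\|_{\mathcal C}\leq4T$.

Both estimates now follow from Theorem \ref{main}.
\end{proof}

\section{Singular orbits and Betti numbers}

The number of toggles also bounds the number of singular orbits and the rank of
homology. For general hyperbolic 3-manifolds, Guzman and Shalen bound the rank of
mod $p$ homology by multiples of the volume, with constants above $150$
\cite{GS}. For the manifolds considered here, the coefficient is below $8$.

\begin{cor}
Let $M$ be as in Theorem \ref{main}. The number of singular orbits plus the
number of cusps is at most $4\Vol(M)/V_3$. For every field $\FF$,
$$\dim H_1(M;\FF)\leq1+8\Vol(M)/V_3.$$
\end{cor}

\begin{proof}
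Each singular orbit or cusp gives at least one orbit of prongs, whose word has
at least two syllables. So by \eqref{syll} there are at most $T$ of them.

The edges generate $H_1(M^\circ,\partial M^\circ;\FF)$. Consider the edges from a
point of $Z$ to the neighbors on one side of a prong. Successive ones differ in
homology by a pivot, and one of them is itself a pivot. So the pivots generate,
and by \eqref{syll} there are at most $2T$ of them. Since $\chi(M^\circ)=0$,
duality gives $\dim H_1(M^\circ;\FF)\leq2T+1$. This group surjects onto
$H_1(M;\FF)$. Finally, $T\leq4\Vol(M)/V_3$.
\end{proof}

\section{Conclusion}

Two gaps remain in Theorem \ref{main}. The first is the factor of four between
our lower bound and Conjecture \ref{conj}. The second is the logarithm, whose
argument is $2$ plus the mean length of a syllable. It is unnecessary for
punctured torus bundles, but we do not expect that it can be dropped in general.
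It would be interesting to refine $T$ to a count that is always comparable to the
volume.

The construction of the cocycle uses little beyond (F1) and (F2). So it may apply
to flows with perfect fits, although one would need another way to evaluate it on
the fundamental class. Finally, there are surfaces without guts which are not
fibers, namely those whose complements are books of $I$-bundles. One could hope
for a single inequality, valid for every incompressible surface, with one term for
the guts and one for the twisting in the $I$-bundle part.

\end{document}
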